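\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\del}{\partial}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\height}{height}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[The Total Rank Conjecture in Characteristic Two: A Short Proof]
{A Short Proof of the Total Rank Conjecture in Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

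\begin{abstract}
VandeBogert and Walker proved that, over a local ring of characteristic two and dimension $d$, a finite free complex in degrees $[0,d+1]$ with nonzero homology of finite length has total rank at least $2^d$. We give a short proof based on Nakayama's lemma and the growth of the Hilbert--Samuel function. The proof puts no restriction on the length of the complex. It therefore establishes the Generalized Total Rank Conjecture for all local rings of characteristic two, a result recently obtained by VandeBogert for regular rings.
\end{abstract}

\maketitle

\section{Introduction}

Several conjectures in commutative algebra assert that a free complex with small support must be at least as large as a Koszul complex. The best known, due to Buchsbaum--Eisenbud \cite{BE} and Horrocks \cite{Har}, bounds each Betti number from below by a binomial coefficient. Adding up these bounds leads to a conjecture of Avramov \cite{AB}:

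\begin{conj}[Total Rank Conjecture]
Over a local ring of dimension $d$, the Betti numbers of a nonzero module of finite length and finite projective dimension add up to at least $2^d$.
\end{conj}

One may ask for the same bound for complexes that are not resolutions:

\begin{conj}[Generalized Total Rank Conjecture]\label{conj:gen}
Over a local ring $R$ of dimension $d$, every bounded complex $P$ of finite rank free modules with nonzero homology of finite length satisfies $\sum_i\rank_R(P_i)\geq 2^d$.
\end{conj}

Walker \cite{Wal} proved the first conjecture for rings of odd characteristic, among others. Iyengar and Walker \cite{IW} disproved the second when $d\geq 8$ and the residual characteristic is not $2$. For rings of characteristic $2$, Conjecture \ref{conj:gen} has been proved in two cases:
\begin{enumerate}
\item when $P$ lies in degrees $[0,d+1]$, by VandeBogert and Walker \cite[Theorems 1.7 and 4.1]{VW}, which settles the Total Rank Conjecture for these rings;
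\item when $R$ is regular, by VandeBogert \cite[Theorem A]{Van}, who also treats differential modules and deduces Carlsson's conjecture \cite{Car}.
\end{enumerate}
The purpose of this paper is to give an elementary proof of (1). The hypothesis on degrees turns out to play no role.

\begin{thm}\label{thm:main}
Let $R$ be a local ring of characteristic $2$ and dimension $d$, and let $P$ be a bounded complex of finite rank free $R$-modules whose homology is nonzero and of finite length. Then
$$
\sum_i\rank_R(P_i)\ \geq\ \beta(P)\ \geq\ 2^d,
$$
where $\beta(P)$ is the total Betti number of $P$.
\end{thm}

Let us explain how the argument differs from the earlier ones. Write $h$ for the length of the total homology. Like ours, they start from the inequality $h(P\otimes_RP)\leq\beta(P)\,h(P)$, whose use goes back to \cite{Wal}. They then bound the left side from below by comparing it with the Frobenius pullback of $P$, and this is where the work lies. In \cite{VW} the comparison uses the Dold--Kan correspondence, Dutta multiplicities, and a vanishing theorem of Roberts proved with dualizing complexes. In \cite{Van} the tensor square is given the Tate differential, and the resulting homology is computed with a spectral sequence. That sequence collapses by Kunz's theorem, which requires $R$ to be regular.

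We use the Tate differential too, but we never compute its homology. Suppose the differential of $P$ is a strictly upper triangular $n\times n$ matrix with entries in $\fm^a$. Cancelling the off-diagonal tensors in the tensor square leaves a differential that is again a strictly upper triangular $n\times n$ matrix, now with entries in $\fm^{2a}$. In the process $h$ grows by a factor of at most $n$. So the operation can be repeated, and after $s$ steps it gives
$$
\ell_R(R/\fm^{2^s})\ \leq\ n^s\,h(P).
$$
The left side grows like $2^{ds}$, and hence $n\geq 2^d$.

Two of the ingredients are borrowed. The tensor square estimate in Lemma \ref{lem:flag} is Walker's, in the form of \cite[Lemma 2.6]{Van}. The deformed Tate differential \eqref{eq:D} and the semicontinuity statement, Lemma \ref{lem:generic}, are from \cite[Proposition 2.5]{Van}; for earlier uses of the Tate construction on tensor squares, see \cite{LT,NS}. We prove both lemmas in full. What is new is the cancellation in Proposition \ref{prop:double} and its iteration, which takes over the role of the Frobenius powers in \cite{VW,Wal}.

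\subsection{Organization of this paper}
Section \ref{sec:background} contains the definition of a flag and two lemmas on lengths. In Section \ref{sec:proof} we prove Theorem \ref{thm:main} and record its consequences for non-local rings and for rings of residual characteristic $2$.

\subsection{Notation}
Rings are commutative and Noetherian, $(R,\fm,k)$ is a local ring unless we say otherwise, and $\ell_R$ denotes length. For a bounded complex $P$ of finite rank free $R$-modules, $\beta(P)=\sum_i\dim_kH_i(P\otimes_Rk)$. Such a complex is \emph{minimal} if its differential has entries in $\fm$. In that case $\beta(P)$ is its total rank.

\section{Background}\label{sec:background}

\subsection{Differential Modules and Flags}
A \emph{differential module} is an $R$-module $C$ with an endomorphism $\del$ such that $\del^2=0$. We put $H(C)=\ker\del/\im\del$ and $h(C)=\ell_RH(C)$. A short exact sequence $0\to C'\to C\to C''\to0$ of differential modules induces the usual long exact sequence in homology. Hence $h(C)\leq h(C')+h(C'')$, and $H(C)\cong H(C'')$ if $H(C')=0$.

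The next definition is a special case of the free flags of Avramov, Buchweitz and Iyengar \cite{ABI}.

\begin{defn}
Let $n,a\geq1$. A \emph{flag of rank $n$ and order $a$} over $R$ is a differential module $(P,\del)$ with an $R$-basis $e_1,\dots,e_n$ such that
$$
\del e_i\in\fm^aP^{(i-1)}\quad\text{for all } i,
$$
where $P^{(i)}=Re_1+\dots+Re_i$ and $P^{(0)}=0$.
\end{defn}

A nonzero minimal complex is a flag of order $1$: take the direct sum of its terms and list a homogeneous basis by increasing homological degree.

\begin{lem}\label{lem:flag}
Let $P$ be a flag of rank $n$ and order $a$.
\begin{enumerate}
\item We have $h(P)\geq\ell_R(R/\fm^a)$.
\item If $R$ has characteristic $2$, then $\delta=\del\otimes1+1\otimes\del$ is a differential on $P\otimes_RP$, and $h(P\otimes_RP,\delta)\leq n\,h(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The element $e_1$ is a cycle, and every boundary lies in $\fm^aP$. So taking the coefficient of $e_1$ defines a surjection $H(P)\to R/\fm^a$.

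(2) We have $\delta^2=2\,\del\otimes\del=0$. The differential submodules $P^{(i)}\otimes_RP$ filter $P\otimes_RP$, and each of the $n$ successive quotients is isomorphic to $(P,\del)$.
\end{proof}

\subsection{Adjoining a Generic Parameter}
Let $R(t)=R[t]_{\fm R[t]}$. This is a local ring with maximal ideal $\fm R(t)$, it is flat over $R$, and $t$ is a unit in it. Tensoring with $R(t)$ takes composition series to composition series, so
\begin{equation}\label{eq:HS}
\ell_{R(t)}\bigl(R(t)/\fm^aR(t)\bigr)=\ell_R(R/\fm^a)\quad\text{for all } a.
\end{equation}
The following lemma says that a generic deformation cannot enlarge homology.

\begin{lem}\label{lem:generic}
Let $\delta$ and $\nu$ be endomorphisms of a finite rank free $R$-module $C$ such that $\delta^2=\nu^2=\delta\nu+\nu\delta=0$. Then
$$
\ell_{R(t)}\,H\bigl(C\otimes_RR(t),\,\delta+t\nu\bigr)\ \leq\ \ell_R\,H(C,\delta).
$$
\end{lem}

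\begin{proof}
Let $S=R[t]_{(\fm,t)}$ and $M=H(C\otimes_RS,\,\delta+t\nu)$, a finitely generated $S$-module. The exact sequence
$$
0\to C\otimes_RS\xrightarrow{\ t\ }C\otimes_RS\to C\to0
$$
embeds $M/tM$ in $H(C,\delta)$. Since $R(t)$ is a localization of $S$, the homology on the left side of the lemma is $M'=M\otimes_SR(t)$. It therefore suffices to show that a strictly increasing chain of submodules of $M'$ gives one of the same length in $M/tM$.

Let $L_1'\subsetneq L_2'$ be submodules of $M'$, with preimages $L_1\subseteq L_2$ in $M$. Then $L_1\neq L_2$, because $L_i'$ is the localization of $L_i$. Also $L_2\cap tM=tL_2$, because $t$ is a unit in $R(t)$. If $L_1$ and $L_2$ had the same image in $M/tM$, we would get
$$
L_2=L_1+(L_2\cap tM)=L_1+tL_2,
$$
contrary to Nakayama's lemma.
\end{proof}

\section{The Total Rank Conjecture in Characteristic 2}\label{sec:proof}

We will obtain Theorem \ref{thm:main} from the corresponding statement for flags.

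\begin{thm}\label{thm:flag}
Let $R$ be a local ring of characteristic $2$ and dimension $d$. If $P$ is a flag of rank $n$ and order $1$ over $R$ with $h(P)<\infty$, then $n\geq2^d$.
\end{thm}

The main step is to double the order of a flag without changing its rank.

\begin{prop}\label{prop:double}
Let $R$ be a local ring of characteristic $2$, and let $P$ be a flag of rank $n$ and order $a$ over $R$. Then there is a flag $Q$ of rank $n$ and order $2a$ over $R(t)$ such that $h(Q)\leq n\,h(P)$.
\end{prop}

\begin{proof}
On $P\otimes_RP$, let $\delta=\del\otimes1+1\otimes\del$ and $\nu(x\otimes y)=x\otimes y+y\otimes x$. These operators commute and have square zero. Since $2=0$, it follows that $D=\delta+t\nu$ is a differential on $T=(P\otimes_RP)\otimes_RR(t)$. Explicitly, for $x,y\in P$,
\begin{equation}\label{eq:D}
D(x\otimes y)=\del x\otimes y+x\otimes\del y+t\,(x\otimes y+y\otimes x).
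\end{equation}
Lemmas \ref{lem:generic} and \ref{lem:flag}(2) give $h(T)\leq n\,h(P)$. By \eqref{eq:D} we have $D(x\otimes x)=\nu(\del x\otimes x)$ and $D(\del x\otimes x)=\del x\otimes\del x+t\,\nu(\del x\otimes x)$, and so
\begin{equation}\label{eq:square}
D(t\,x\otimes x+\del x\otimes x)=\del x\otimes\del x.
\end{equation}

Let $\fn=\fm R(t)$. For $0\leq r\leq n$, let $T^{(r)}\subseteq T$ be the span of the $e_i\otimes e_j$ with $i,j\leq r$. It is stable under $D$, so it contains the $r^2$ elements
\begin{equation}\label{eq:basis}
e_i\otimes e_j\ \ (i<j\leq r),\qquad D(e_i\otimes e_j)\ \ (i<j\leq r),\qquad e_i\otimes e_i\ \ (i\leq r).
\end{equation}
Modulo $\fn T^{(r)}$ we have $D(e_i\otimes e_j)\equiv t\,(e_i\otimes e_j+e_j\otimes e_i)$, and $t$ is a unit. Thus the elements \eqref{eq:basis} form a basis of $T^{(r)}$ modulo $\fn$, and hence a basis of $T^{(r)}$.

Take $r=n$, and let $W\subseteq T$ be the span of the first two families in \eqref{eq:basis}. The map $D$ carries the first family bijectively to the second and kills the second. So $W$ is a differential submodule with $H(W)=0$, and $Q=T/W$ satisfies
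$$
h(Q)=h(T)\leq n\,h(P).
$$
Let $f_i\in Q$ be the class of $t\,e_i\otimes e_i$. The bases \eqref{eq:basis} show that $f_1,\dots,f_n$ is a basis of $Q$, and that the image of $T^{(r)}$ in $Q$ is the span $Q^{(r)}$ of $f_1,\dots,f_r$.

Finally, $\del e_i\otimes e_i$ lies in $W$, since $\del e_i\in P^{(i-1)}$. Hence $f_i$ is also the class of $t\,e_i\otimes e_i+\del e_i\otimes e_i$. By \eqref{eq:square}, $Df_i$ is the class of $\del e_i\otimes\del e_i$, which lies in $\fn^{2a}T^{(i-1)}$. Therefore $Df_i\in\fn^{2a}Q^{(i-1)}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
Apply Proposition \ref{prop:double} $s$ times, adjoining a new variable each time. The result is a flag $Q$ of rank $n$ and order $2^s$ with $h(Q)\leq n^sh(P)$. By \eqref{eq:HS}, it is defined over a local ring with the same Hilbert--Samuel function as $R$. Lemma \ref{lem:flag}(1) now gives
$$
\ell_R(R/\fm^{2^s})\ \leq\ n^s\,h(P)\quad\text{for all } s\geq0.
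$$
For $a\gg0$, the length $\ell_R(R/\fm^a)$ is a polynomial in $a$ of degree $d$ \cite[Theorem 13.4]{Mat}, so it is at least $c\,a^d$ for some constant $c>0$. Thus $c\,(2^d/n)^s\leq h(P)<\infty$ for all large $s$, which forces $n\geq2^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first inequality is clear. If a matrix of the differential of $P$ has a unit entry, a change of basis splits off a summand $0\to R\xrightarrow{1}R\to0$. Removing it changes neither $H(P)$ nor $\beta(P)$, so we may assume that $P$ is minimal. As $H(P)\neq0$, it is then a flag of rank $\beta(P)\geq1$ and order $1$, and Theorem \ref{thm:flag} applies.
\end{proof}

The following consequences are deduced as in \cite{VW}, where the argument for the second is credited to Avramov.

\begin{cor}
Let $P$ be a bounded complex of finitely generated projective modules over a ring $R$, with $H(P)\neq0$.
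\begin{enumerate}
\item If $R$ has characteristic $2$ and connected spectrum, then $\sum_i\rank_R(P_i)\geq2^c$, where $c=\height\ann_RH(P)$.
\item If $R$ is local of residual characteristic $2$ and $H(P)$ has finite length, then $\beta(P)\geq2^{\dim(R/2R)}\geq2^{\dim(R)-1}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $\fp$ be a minimal prime over $\ann_RH(P)$. Then $H(P_\fp)$ is nonzero of finite length and $\dim R_\fp\geq c$, so we can apply Theorem \ref{thm:main} to $P_\fp$.

(2) The complex $P_\fp$ is contractible for every prime $\fp\neq\fm$, so $P/2P$ has homology of finite length. This homology is nonzero because $\beta(P/2P)=\beta(P)>0$. Now apply Theorem \ref{thm:main} over $R/2R$.
\end{proof}

\begin{rem}
The expression $t\,x\otimes x+\del x\otimes x$ in \eqref{eq:square} is familiar from the chain-level construction of Steenrod squares \cite{May}.
\end{rem}

\begin{rem}
A small example shows why we work with flags rather than complexes. Let $P$ be the Koszul complex on $u,v\in\fm$, so that $\del e_2=ue_1$, $\del e_3=ve_1$ and $\del e_4=ve_2+ue_3$. Then
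$$
Df_2=t^{-1}u^2f_1,\qquad Df_3=t^{-1}v^2f_1,\qquad Df_4=t^{-1}(v^2f_2+u^2f_3)+t^{-3}u^2v^2f_1.
$$
Up to the unit $t^{-1}$, this is the Frobenius pullback of $P$ together with a correction term that does not respect the homological grading. The proof never needs to identify such terms. It uses only that they are triangular and lie in a high power of the maximal ideal.
\end{rem}

\end{document}
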